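# The three-dimensional Brezis–Nirenberg problem without symmetry, and the exact solvability range on hyperbolic space

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $N\ge3$ and $1<p\le p_*=\frac{N+2}{N-2}$. Consider

$$-\Delta_{\mathbb H^N}u-\lambda u=|u|^{p-1}u,\qquad u\in H^1(\mathbb H^N).\tag{1}$$

The following was known.

- If $p<p_*$ and $\lambda<(N-1)^2/4$, there are sign-changing solutions of arbitrarily large energy [BS].
- If $p=p_*$ and $\lambda\le N(N-2)/4$, the only solution is zero [GS].
- Let $p=p_*$ and $N(N-2)/4<\lambda<(N-1)^2/4$. A positive solution exists exactly when $N\ge4$ [MS]. There are infinitely many solutions if $N\ge7$ [GS], and at least $\lfloor N/4\rfloor$ nonradial ones if $N\ge4$ [MM]. For $N=3$, to my knowledge, no nonzero solution was known for any $\lambda$.
- If $\lambda>(N-1)^2/4$, there are no positive solutions [MS] and no solutions with certain large symmetry groups [MM]. The general case is Question 3 of [MM].

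**Theorem A.** *Equation (1) has a nonzero solution if and only if $\lambda<(N-1)^2/4$ and, when $p=p_*$, also $\lambda>N(N-2)/4$. In all these cases it has sign-changing solutions of arbitrarily large energy.*

The main new case is $N=3$, $p=5$, $3/4<\lambda<1$. Its proof uses no symmetry, and it also applies to the original Brezis–Nirenberg problem on a smooth bounded domain $\Omega\subset\mathbb R^3$:

$$-\Delta u-\lambda u=u^5,\qquad u\in H^1_0(\Omega).\tag{2}$$

If $\lambda$ is not a Dirichlet eigenvalue, define the Robin function $\varphi_\lambda$ by writing the Green function of $-\Delta-\lambda$ near $x$ as $\frac1{4\pi|z-x|}-\varphi_\lambda(x)+o(1)$. The method of [BN] gives a positive solution for $\lambda_*<\lambda<\lambda_1$. The threshold $\lambda_*>0$ is the first zero of $\lambda\mapsto\min\varphi_\lambda$ [D].

Existence in the gap $0<\lambda<\lambda_*$, for the ball, was Brezis' Open Problem 1.1 [B]. Sun, Wei and Yang solved it [SWY1], and treated small $\lambda$ under weaker symmetry assumptions [SWY2]. They asked for infinitely many solutions on every strictly star-shaped domain, for every $\lambda>0$. Cheikh Ali and Premoselli found a solution for $\lambda$ in an interval to the left of each eigenvalue; see the account in [HLWW].

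**Theorem B.** *Let $\Omega\subset\mathbb R^3$ be any smooth bounded domain.*

*(a) Suppose that $\lambda>0$ is not an eigenvalue and $\min\varphi_\lambda>0$. Then (2) has sign-changing solutions of arbitrarily large energy. In particular this holds for every $\lambda\in(0,\lambda_*)$.*

*(b) Problem (2) has a nonzero solution for every $\lambda>0$ outside a discrete set.*

I do not prove infinite multiplicity in (2) at eigenvalues or when $\min\varphi_\lambda\le0$.

**Method.** We start from the crown of [DMPP]: $k$ small bubbles on a great circle of $S^3$, against a constant of the opposite sign. We replace *one* bubble by a sign-changing solution inverted near one of its zeros, a building block taken from [SWY1]. We then project to $\mathbb R^3$ from a point inside the chain, and shrink the result into $\Omega$.

The exceptional bubble has a large $L^2$ norm but a small far field. This lets the $\lambda$-term balance the Robin term, for fixed $\lambda$, as $k\to\infty$. Using $k$ as the parameter goes back to [WY]. The Fourier analysis of the chain follows an idea of [MW].

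## 2. Preliminaries

In §§2–7 we seek critical points of

$$J(u)=J_0(u)-\tfrac12\int au^2,\qquad J_0(u)=\tfrac12\|u\|^2-\tfrac16\int u^6,\qquad \|u\|^2=\int|\nabla u|^2,$$

on $H_0^1(\Omega)\subset D^{1,2}(\mathbb R^3)$. There are two cases.

- **(E)** $\Omega$ and $a\equiv\lambda$ are as in Theorem B(a).
- **(H)** $\Omega$ is the unit ball and $a=(4\lambda-3)(1-|z|^2)^{-2}$, with $3/4<\lambda<1$. This is the conformal form of (1) for $N=3$, $p=5$.

In both cases $a>0$, and $-\Delta-a:H_0^1\to H^{-1}$ is invertible. Let $\mathsf G_x$ be its Green function, extended by zero. Put $\Phi(z)=1/(4\pi|z|)$, $H_x=\Phi(\cdot-x)-\mathsf G_x$ and $\varphi(x)=H_x(x)$. Since $\Delta H_x=a\mathsf G_x$ in $\Omega$, integration by parts gives

$$\varphi(x)=\|H_x\|^2-\int a\mathsf G_x^2.\tag{3}$$

In case (E), $\varphi$ is smooth and tends to $+\infty$ at $\partial\Omega$. In case (H), the hyperbolic Green function $e^{-\sqrt{1-\lambda}\rho}/(4\pi\sinh\rho)$ gives $\varphi(0)=\sqrt{1-\lambda}/(2\pi)>0$.

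**The sphere.** Regard $S^3\subset\mathbb C\times\mathbb R^2$ as the unit quaternions and $\mathbb R^3$ as the imaginary quaternions, with $e_1=i$. The stereographic chart $\sigma(z)=(2+z)(2-z)^{-1}$ has conformal factor $(1+|z|^2/4)^{-1}$. Distances on $S^3$ are chordal.

On $S^3$ put $P=-\Delta+\frac34$ and $\|v\|^2=\int vPv$. The Green function of $P$ is $G(s,s')=1/(4\pi|s-s'|)$. A conformal map $\Theta$ pushes $v$ forward to $(|D\Theta|^{-1/2}v)\circ\Theta^{-1}$, preserving $\|v\|$ and $J_0$.

Let $U=3^{1/4}(1+|z|^2)^{-1/2}$, and let $\bar u=(3/4)^{1/4}$ be the constant solution on $S^3$. A critical point of $J_0$ is *nondegenerate* if the kernel of $J_0''$ is the tangent space of its Möbius orbit. It is classical that $U$ is nondegenerate.

**Notation.** Let $k$ be large, $h=2\pi/k$ and $L=\log k$. Constants are independent of $k$. We write $X\lesssim Y$, or $X=\tilde O(Y)$, if $|X|\le CL^CY$.

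Three elementary devices will turn $C^0$ expansions into differentiable ones.

**Interpolation.** For $l<n$, Taylor's formula on $[-\tau,\tau]$ gives

$$|f^{(l)}(0)|\le C_n\big(\tau^{-l}\sup|f|+\tau^{n-l}\sup|f^{(n)}|\big).\tag{4}$$

**Moving many points.** Call a family of curves $X_j(t)$ in $\mathbb R^3$ or $S^3$ *tame* if, for all $l\ge1$,

$$|\partial_t^lX_j|\le C_l,\qquad|\partial_t^l(X_i-X_j)|\le C_l|X_i-X_j|.$$

The maps $X_j(0)\mapsto X_j^{(l)}(0)/l!$ then extend to maps $Y_l$ with bounded Lipschitz norms. Fix $n$ and put $\Psi_t=\mathrm{id}+\sum_{l=1}^nt^lY_l$, normalized to length one on $S^3$. This map is bi-Lipschitz for small $t$. At $t=0$,

$$|\partial_t^l(\Psi_t(z)-X_j(t))|\le C_n|z-X_j(0)|\qquad(l\le n).\tag{5}$$

After changing variables by $\Psi_t$, the coefficients of the Dirichlet integral and of the volume form have bounded $t$-derivatives in $L^\infty$.

**Implicit differentiation.** Let $I_t$ be a polynomial of degree six on a Hilbert space. Suppose it has a bounded critical point at which the Hessian has bounded inverse. If the nonconstant coefficients of $I_t$ and their first $n$ derivatives are bounded, then the first $n$ derivatives of the critical value minus $I_t(0)$ are bounded.

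## 3. The energy of a chain

Indices lie in $\mathbb Z_k$ and are represented with $|j|\le k/2$. For $q\asymp h/L$ and $\zeta=(\alpha_j,\beta_j,\nu_j)_j$, where $\nu_j\in\mathbb R^2$, put

$$q_j=q(1+\alpha_j),\qquad x_j=\Big(\sqrt{1-h^2|\nu_j|^2}\,e^{ih(j+\beta_j)},\,h\nu_j\Big).$$

Let $\mathcal Z$ be the space where $\sum\beta_j=0$ and $\sum\nu_je^{ijh}=0$, with norm

$$\|\zeta\|^2=\sum_j\big(\alpha_j^2+|\beta_{j+1}-\beta_j|^2+|\nu_{j+1}-\nu_j|^2+h^2|\nu_j|^2\big).$$

For $\|\zeta\|\le c$, with $c$ small, we have $|x_i-x_j|\asymp h|i-j|$.

Fix $\psi\in C_c^\infty(-\frac14,\frac14)$ equal to $1$ near $0$. Let $G^k$ be the kernel of $\psi(\sqrt P/k)P^{-1}$. It is a polynomial of degree less than $k/4$ in each variable, and depends only on $r=|s-s'|$. The standard dyadic kernel bounds for smooth spectral multipliers give

$$|\partial_r^lG^k|\le C_l(r+h)^{-1-l},\qquad|G-G^k|\le Ch^2r^{-1}(r+h)^{-2}.\tag{6}$$

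Put $\Gamma=\sum q_jG^k(\cdot,x_j)$. Its majorant $\sum q/(|\cdot-x_j|+h)$ is bounded, and is $O(1/L)$ in every $L^t$ with $t<\infty$.

The kernel of $P-5\bar u^4$ is the space $\mathcal H_1$ of linear functions. The implicit function theorem therefore gives $w\perp\mathcal H_1$ and $\ell\in\mathcal H_1$ such that

$$Pw=(w+\Gamma)^5+\ell,\qquad \|w+\bar u\|_{W^{2,4}}\le C/L.$$

In particular $w$ is bounded in $C^1$. Define

$$\mathcal N(\Gamma)=\tfrac12\|w\|^2-\tfrac16\int(w+\Gamma)^6,\qquad F(\zeta)=\mathcal N(\Gamma)-\tfrac12\sum_{i\ne j}q_iq_jG(x_i,x_j).$$

Differentiating in a direction $\gamma=\dot\Gamma$ gives $|\dot\ell|\le C\|\gamma\|_{6/5}$ and

$$\mathcal N'\gamma=-\int(w+\Gamma)^5\gamma,\qquad \mathcal N''(\gamma,\gamma)=-5\int(w+\Gamma)^4\gamma^2+O(\|\gamma\|_{6/5}^2).\tag{7}$$

**Proposition 1.** *There is $q=(2\pi\bar u+o(1))h/L$ for which $F'(0)=0$ and the following hold on $\mathcal Z$.*

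*(a) If $\|\zeta\|\le c$, then $\|F''(\zeta)\|\lesssim h$ and $|\ell|\lesssim h^{1/2}\|\zeta\|$.*

*(b) If $\|\zeta\|\le c/2$, then $F(\zeta)=F(0)+\frac12F''(0)(\zeta,\zeta)+O(h^{0.98}\|\zeta\|^3)$.*

*(c) $\|F''(0)^{-1}\|\lesssim h^{-1}$.*

**Proof.** At $\zeta=0$ the degree bound makes $\Gamma$ invariant under $O(2)\times O(2)$. So $w$ is invariant and $\ell=0$. The derivatives of $F$ in the positions vanish by symmetry. All its derivatives in the $q_j$ are equal, with value

$$\bar u+o(1)-q\frac{L+O(1)}{2\pi h}.$$

Choose $q$ by the intermediate value theorem.

**(a)** Move along a line with $\|\dot\zeta\|=1$. Put

$$e_j=|\dot\alpha_j|+h|\dot\beta_j|+h|\dot\nu_j|,\qquad e_{ij}=e_i+e_j+\frac{|\dot\beta_i-\dot\beta_j|+|\dot\nu_i-\dot\nu_j|}{|i-j|}.$$

The discrete Poincaré inequality gives $\sum_ie_{i,i+n}^2\le C$ for every $n\neq0$. Also

$$|\partial_t^l(x_i-x_j)|\le C_l|x_i-x_j|e_{ij}^l.$$

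Thus the $x_j$ are tame, and every derivative of order at least two of the pair sum is $O(q^2L/h)$.

By (6), $|\dot\Gamma|\le Cq\sum e_j(|\cdot-x_j|+h)^{-2}$. Hence

$$\|\dot\Gamma\|_2^2\le Cq^2\sum_{i,j}\frac{e_ie_j}{|x_i-x_j|+h}\lesssim h,\qquad \|\ddot\Gamma\|_1\le CqL\sum e_j^2\lesssim h.$$

Now use (7).

**(b)** By (5) and (6), the $t$-derivatives of $\Gamma\circ\Psi_t$ are bounded in $L^6$. Apply implicit differentiation to $\frac12\|w\|^2-\frac16\int(w+\Gamma)^6-\int\ell w$, as a function of $(w,\ell)$. This gives $|\partial_t^nF|\le C_n$. Then (4), applied to $\partial_t^2F$ with $\tau=h^{0.01}$, gives $|\partial_t^3F|\le Ch^{0.98}$.

**(c)** By symmetry, the Hessian separates $(\alpha,\beta)$ from $\nu$, and separates the Fourier modes $k^{-1/2}e^{imjh}$. It suffices to take $0\le m\le k/2$.

Let $K(\vartheta)=1/(2\sin\frac\vartheta2)$, and let $\sum'$ run over $\vartheta=h,\dots,(k-1)h$. Put

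$$A_m=\sum\nolimits'K\cos m\vartheta,\quad A_m'=-\sum\nolimits'K'\sin m\vartheta,\quad A_m''=\sum\nolimits'K''(1-\cos m\vartheta).$$

We have

$$A_n-A_{n+1}=\sum\nolimits'\sin(n+\tfrac12)\vartheta=\cot\frac{(2n+1)h}4.\tag{8}$$

Therefore $hA_m=2\log\frac k{1+m}+O(1)$.

*Longitudinal modes.* Let $\hat\alpha,\hat\beta$ be the amplitudes, and put $\tau=imh\hat\beta$. Then $\|\zeta\|^2\asymp|\hat\alpha|^2+|\tau|^2$. Rotation invariance gives $\mathcal N'\ddot\Gamma=0$. The degree bound gives the exact formula

$$\dot\Gamma=\frac q{h\sqrt k}(\hat\alpha-\tau)\int_0^{2\pi}e^{im\vartheta}G^k(\cdot,e^{i\vartheta})\,d\vartheta.$$

The integral is bounded in $L^2$. By the Riemann–Lebesgue lemma applied to $G$, it tends to zero as $m\to\infty$, uniformly in $k$. Expanding the pair sum, we obtain for $m\ge1$

$$-\frac{4\pi h}{q^2}F''=hA_m|\hat\alpha|^2-\frac{2hA_m'}m\operatorname{Re}(\hat\alpha\bar\tau)+\frac{hA_m''}{m^2}|\tau|^2+n_m|\hat\alpha-\tau|^2.$$

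Here $n_m=O(1)$, and $n_m\to0$ as $m\to\infty$. All coefficients are $O(L)$. It therefore suffices to bound the determinant away from zero along every sequence with $k\to\infty$ and $mh\to\xi\in[0,\pi]$.

Suppose $\xi=0$, and use the variables $(\hat\alpha-\tau,\tau)$. The first diagonal entry is $hA_m+n_m\to+\infty$. Since $(1-\cos m\vartheta)K=\sum_{n=0}^{m-1}\sin(n+\frac12)\vartheta$, identity (8) shows that the second is

$$\frac h{m^2}\sum\nolimits'[(1-\cos m\vartheta)K]''=-\frac h{m^2}\sum_{n=0}^{m-1}(n+\tfrac12)^2\cot\frac{(2n+1)h}4\longrightarrow-1.$$

So the determinant tends to $-\infty$.

Suppose $\xi>0$. The determinant tends to $4(2gg''-g'^2)/\xi^2$, where $g(\xi)=\sum_{n\ge1}n^{-3}(1-\cos n\xi)$. This limit is negative: $g'^2-2gg''$ vanishes at $0^+$ and has derivative $g\cot(\xi/2)>0$ on $(0,\pi)$.

For $m=0$ only $\hat\alpha$ occurs. Its coefficient is $hA_0+O(1)\to\infty$.

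*Transverse modes.* To second order in $\nu$, with $d_{ij}=|e^{i\,ih}-e^{i\,jh}|$ denoting the unperturbed distance,

$$|x_i-x_j|^2=d_{ij}^2+h^2\big(|\nu_i-\nu_j|^2-\tfrac12d_{ij}^2(|\nu_i|^2+|\nu_j|^2)\big).$$

For a mode of unit amplitude the pair sum therefore contributes

$$\frac{q^2h^2}{8\pi}(S_m-S_1),\qquad S_m=2\sum\nolimits'K^3(1-\cos m\vartheta).$$

For bounded $m$ we have $hS_m=2m^2L+O(1)$. For all $m\geq 1$, the terms with $\vartheta\le\pi/m$ give $hS_m\ge cm^2\log(k/m)$. Consequently

$$h|S_m-S_1|\ge c(1+m^2)\log\frac k{1+m}\qquad(m\ne1).\tag{9}$$

Let $\gamma_m$ be the corresponding $\dot\Gamma$. For $s\in S^3$, let $d$ be its distance to the circle and $\vartheta(s)$ the argument of its complex component. By (6), the transverse derivative of $G^k(s,\cdot)$ at $x_j$ is $O(d(|s-x_j|+h)^{-3})$. Summing over $j$,

$$|\gamma_m|\le Cq\,k^{-1/2}/d,\qquad|\gamma_m-e^{im\vartheta(s)}\gamma_0|\le Cq\,k^{-1/2}m.$$

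The term $\mathcal N'\ddot\Gamma$ is independent of $m$. By (7), the contribution of $\mathcal N$ is thus a constant plus $O(q^2h(1+m))$. It vanishes for $m=1$, because that mode is a rotation and its pair contribution is zero. So it is $O(q^2h(1+m))$ for all $m$, which is negligible by (9).

Finally, $\|\zeta\|^2\asymp h^2(1+m^2)$, and $m=1$ is excluded from $\mathcal Z$. ∎

From now on $q$ is fixed in this way. Put

$$\delta=(q^2/h)^{1/10},$$

so that $h$ and $q$ equal $\delta^{10}$ up to powers of $L$.

## 4. The configurations

**Proposition 2.** *There is a smooth nondegenerate sign-changing solution $B$ of $PB=B^5$ on $S^3$.*

This is the type of result proved in [MW]. The preprint version of that paper treats dimensions at least four, so I include a proof. It uses the **free case** of the construction below: $\Omega=\mathbb R^3$, $a=0$, $\chi=1$, the bubble $V_0$ is standard like the others, and all parameters except $\zeta$ are frozen. The free case does not involve $B$. Proposition 2 is deduced from it in §7.1.

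For $\varrho\in SO(4)$ put $b_\varrho(z)=(1+|z|^2/4)^{-1/2}B(\varrho\sigma(z))$. Taylor expansion at $-1\in S^3$ gives

$$b_\varrho=\mathsf q(\varrho)\Phi-\mathsf d(\varrho)\cdot\nabla\Phi+O(|z|^{-3}).\tag{10}$$

Here $\mathsf q$ and $\mathsf d$ are fixed nonzero multiples of the value and the gradient of $B\circ\varrho$ at $-1$. By Hopf's lemma, $B$ has a zero with nonzero gradient. Hence

$$\mathcal S=\{\mathsf q=0,\ 3\mathsf d_1^2>|\mathsf d|^2\}$$

is a nonempty hypersurface of $SO(4)$. Near it we use tubular coordinates $(\theta,\mathsf q)$ with $\theta\in\mathcal S$. Note that $b_\theta\in L^2(\mathbb R^3)$.

Our parameters are $\zeta\in\mathcal Z$, with $\|\zeta\|\lesssim\delta$, and

$$(t_1,t_2,\theta,\omega,x,R)\in(0,\infty)^2\times\mathcal S\times(\mathbb R^3\setminus\mathbb Ze_1)\times\Omega\times SO(3).$$

The latter range over a fixed compact set. Fix $\chi\in C_c^\infty(\Omega)$ equal to $1$ near the range of $x$. Put

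$$\epsilon=t_1h\delta^2,\qquad\eta=t_2h\delta^4.$$

**The bubbles.** Let $\varrho$ have coordinates $(\theta,q_0\eta^{-1/2})$. The second coordinate is $O(\delta^3)$. Set

$$y=\eta^{3/2}\mathsf d(\varrho)/q_0=O(h\delta),\qquad z_0=x_0\sigma(-y),\qquad\mu_0=\eta.$$

For $j\ne0$ set $z_j=x_j$ and $\mu_j=(q_j/\int U^5)^2\lesssim h^2$.

Let $U_j$ be the push-forward of $U$ by $z\mapsto z_j\sigma(\mu_jz)$. Let $V_j=U_j$ for $j\ne0$, and let $V_0$ be the push-forward of $b_\varrho$ by the same map with $j=0$. Add an index $\infty$, with $U_\infty=\bar u$ and $V_\infty=-\bar u$; this corresponds to $\mu_\infty=2$ and $z_\infty=z_{\lfloor k/2\rfloor}$.

Summing over all indices, put $Z=\sum V_j$ and $\mathsf U=\sum U_j$. We have $|V_j|\le CU_j$. Let $E_j=\ker J_0''(V_j)$.

**The projection.** From here through §7, $p$ denotes the point $x_0\sigma(h\omega)$. Define

$$\Theta(s)=x+\epsilon R\big(\tfrac12+(s-p)^{-1}p\big).$$

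This is a conformal map to $\mathbb R^3$. It satisfies $\Theta(p)=\infty$, $\Theta(-p)=x$, $|D\Theta|=\epsilon|s-p|^{-2}$, and

$$\Theta(s)-\Theta(s')=\epsilon R\big((s-p)^{-1}(s'-s)(s'-p)^{-1}p\big).\tag{11}$$

We use the same letter for a function on $S^3$ and for its push-forward to $\mathbb R^3$.

**Estimates on the sphere.** For $j\in\mathbb Z_k$ let $r_j=|s-z_j|$ and $\mathsf B_j=\{r_j<ch\}$. Choose $c$ so that the doubles of these balls are disjoint and avoid $p$. For $0<|j|\le k/4$,

$$\sigma^{-1}(x_0^{-1}x_j)=jh\big(e_1+\tilde O(\delta)+O(j^2h^2)\big).\tag{12}$$

The same holds with $z_0$ in place of $x_0$.

For $j\ne0$ we have $V_j=\frac{q_j}{4\pi}(r_j^2+\mu_j^2(1-r_j^2/4))^{-1/2}$. Hence

$$|V_j-q_jG(\cdot,x_j)|\le Cq\mu_j^2\,r_j^{-1}(r_j+\mu_j)^{-2}.\tag{13}$$

For $s=z_0\sigma(z)\notin\mathsf B_0$, compare (10) with the Taylor expansion of $\Phi(z-y)$. This gives

$$V_0=q_0G(s,x_0)-\tfrac{q_0}2\big(1+\tfrac{|z|^2}4\big)^{1/2}\nabla^2\Phi(z)(y,y)+O\big(qh^2(\delta^3r_0^{-3}+\delta^2r_0^{-1})\big).\tag{14}$$

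In particular, for every $j\in\mathbb Z_k$, outside $\mathsf B_j$,

$$|V_j|+r_j|\nabla V_j|\lesssim h/r_j,\qquad|V_j-q_jG^k(\cdot,x_j)|\lesssim(h/r_j)^3.\tag{15}$$

We also need the conformally invariant estimates

$$\mathsf U^4\le C\sum U_j^4,\qquad\Big\|\mathsf U^5-\sum U_j^5\Big\|_{6/5}+\Big\|\mathsf U^4-\sum U_j^4\Big\|_{3/2}\to0.\tag{16}$$

The first follows from $\mathsf U\le C+U_0+\sum_{j\ne0}U_j1_{\mathsf B_j}$.

For the second, $\mathsf U-\bar u\to0$ in $L^6$ outside the balls. On $\mathsf B_j$ we have $\mathsf U-U_j\le\rho_j$, where $\rho_0\lesssim1$ and $\rho_j\lesssim1+\delta^{-3}/|j|$ for $j\ne0$. Each ball contributes at most $C((\mu_j^{1/2}\rho_j)^{6/5}+h^3\rho_j^6)$ to either integral. The sum of these bounds tends to zero.

**Estimates in $\mathbb R^3$.** Put $X_j=\Theta(z_j)$ and $m_j=\epsilon\mu_j|z_j-p|^{-2}$. Then $m_0\lesssim\delta^6$, $m_\infty\lesssim\delta^{12}$, and $m_j\lesssim\delta^{12}/j^2$ otherwise. Thus

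$$|X_j-x|\le C\delta^2,\qquad\sum m_j^{1/2}\lesssim\delta^3,\qquad U_j\asymp\frac{m_j^{1/2}}{m_j+|\cdot-X_j|}.\tag{17}$$

Call a curve of parameters *admissible* if $\zeta$ is affine with $\|\dot\zeta\|\le1$, and the other parameters have bounded derivatives of all orders. Along such a curve the points $z_j,p$ form a tame family. By (11), so do the $X_j$. Also, $\log m_j$ has bounded derivatives.

The Möbius maps $z\mapsto(\Theta(z_j\sigma(\mu_jz))-X_j)/m_j$ fix $0$ and have an orthogonal derivative there. By (11), they and their $t$-derivatives are bounded on $|z|\le1$. They therefore stay in a compact subset of the Möbius group, with bounded $t$-derivatives. Hence

$$V_j=m_j^{-1/2}f_j\big((\cdot-X_j)/m_j\big),\qquad|\partial_t^l\nabla^if_j|\le C_{l,i}(1+|z|)^{-1-i}.$$

Choose $\Psi_t$ equal to the identity outside $\{\chi=1\}$. By (5), at $t=0$,

$$|\partial_t^l(V_j\circ\Psi_t)|\le C_nU_j\qquad(l\le n).\tag{18}$$

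The same bound holds for unit vectors of $E_j$, transported by the same Möbius maps as $V_j$.

## 5. A reduction uniform in $k$

A *configuration* is a tuple $\mathbf V=(V_j)$ in the product of the Möbius orbits in $D^{1,2}(\mathbb R^3)$. Let $\Pi_j$ be the orthogonal projection onto $E_j$. Give $E=\bigoplus E_j$ the $\ell^2$ norm. The norm is constant on each orbit, so $\Pi_jV_j=0$. Define

$$\mathcal C(u)=\big((\Pi_ju)_{j\in\mathbb Z_k},\ \Pi_\infty(u-Z)\big),\qquad\mathcal L(u,\mathbf c)=J(u)-\langle\mathbf c,\mathcal C(u)\rangle.$$

**Proposition 3.** *For large $k$, the functional $\mathcal L$ has a unique critical point $(u,\mathbf c)$ in a ball of fixed radius about $(\chi Z,0)$ in $H_0^1\times E$. This point lies at distance $o(1)$ from the center, and $\mathcal L''$ has uniformly bounded inverse on the ball. The critical value $\mathcal J$ depends smoothly on the configuration. Moreover:*

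*(a) Along admissible curves, $|\partial_t^n\mathcal J|\le C_nk^6$.*

*(b) If $\mathcal J$ is critical in the parameters of §4, then $J'(u)=0$. In case (H) one may keep $x=0$ fixed. In the free case it suffices to vary $\zeta$.*

**Proof.** *The linear estimate.* Define $T_jv=\sqrt5\,V_j^2v\in L^2$ and $T=(T_j)$. On $S^3$,

$$\int U_j^4(s')|s-s'|^{-2}ds'\le C\mu_j(\mu_j+r_j)^{-2}.$$

So the squared Hilbert–Schmidt norm of $T_iT_j^*$ is at most $C\mu_i\mu_j|z_i-z_j|^{-2}$ for distinct $i,j\in\mathbb Z_k$. It is at most $C\mu_j$ when $i=\infty$. The sum of these bounds tends to zero. Therefore

$$TT^*=M+o(1),\qquad M=\operatorname{diag}(T_jT_j^*).$$

Each block of $M$ is unitarily equivalent to one of two fixed compact operators. Hence $I-M$ has kernel $\bigoplus T_jE_j$, and is uniformly invertible on the orthogonal complement. The same argument with $U_j$ in place of $V_j$ gives

$$\int\mathsf U^4v^2\le C\sum\int U_j^4v^2\le C\|v\|^2.\tag{19}$$

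Let $\mathcal Rv\in H_0^1$ solve $(-\Delta-a)\mathcal Rv=-\Delta v$. Take $v=T^*\mathbf f$ with $\|\mathbf f\|\le1$. By (17), $\Delta v\to0$ in $L^1(\mathbb R^3)$ and in $L^{6/5}(\{\chi\ne1\})$. The first limit gives $v\to0$ in $L^2(\Omega)$. Testing with $(1-\chi)^2v$ then gives $\|(1-\chi)v\|\to0$. Since

$$(-\Delta-a)(\mathcal Rv-\chi v)=-\Delta((1-\chi)v)+a\chi v,$$

we conclude that $T\mathcal RT^*=M+o(1)$.

By (16), in the Hessian at $(\chi Z,0)$ we may replace $(\chi Z)^4$ by $\sum V_j^4$. Suppose the resulting operator maps $(v,\mathbf c)$ to a vector of norm $e$. Put $\hat{\mathbf c}=(T_jc_j)$, so that $\|\hat{\mathbf c}\|=\|\mathbf c\|$. Then

$$v=\mathcal RT^*(Tv+\hat{\mathbf c})+O(e),\qquad(I-M)Tv-\hat{\mathbf c}=O(e)+o(\|v\|+\|\mathbf c\|).$$

The two terms on the left of the second equation are orthogonal. The component of $Tv$ in $\ker(I-M)$ is $(T_j\Pi_jv)=O(e)$. It follows that $\|v\|+\|\mathbf c\|\le Ce$. The Hessian is self-adjoint, so it is uniformly invertible.

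*The nonlinear problem.* By (19) and Hölder's inequality, $\mathcal L''$ is uniformly Lipschitz on bounded sets about $(\chi Z,0)$. We also have

$$\Big\|\Big(\int U_j^5(\mathsf U-U_j)\Big)_j\Big\|_{\ell^2}\le C\Big\|\mathsf U^5-\sum U_j^5\Big\|_{6/5}.\tag{20}$$

Since $\|\Pi_jv\|\le C\int U_j^5|v|$, estimates (16), (17) and (20) give $\mathcal L'(\chi Z,0)=o(1)$. The contraction principle now applies. It also gives

$$\sup_j\int U_j^5|u-V_j|\to0.\tag{21}$$

**(a)** Consider the polynomial $(v,\mathbf c)\mapsto\mathcal L(\chi Z+v\circ\Psi_t^{-1},\mathbf c)$. Use $-\Delta V_j=V_j^5$ and $\langle c_j,\cdot\rangle=5\int V_j^4c_j\,(\cdot)$, and then change variables.

By (18), the $t$-derivatives of its term linear in $v$ have density at most $C(\mathsf U^5-\sum U_j^5+a\mathsf U)$ where $\chi=1$. Elsewhere the density is at most $C\sum m_j^{1/2}$. The derivatives of the term linear in $\mathbf c$ are bounded by (17) and (20). Those of the higher coefficients are bounded by (19).

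The derivatives of the constant term are at most $C_n(1+\int\mathsf U^6)\le C_nk^6$. Implicit differentiation proves (a).

**(b)** Differentiate the constraint with respect to $\mathbf V$, keeping $u$ fixed. For a transported unit vector $Y\in E_j$ with $j\ne\infty$,

$$\partial_t\langle Y,u\rangle=\langle\dot Y,u-V_j\rangle-\langle Y,\dot V_j\rangle,\qquad|\Delta\dot Y|\le C\|\dot V_j\|U_j^5.$$

For $j=\infty$, the derivative is $\langle\dot Y,u-Z\rangle-\langle Y,\dot Z\rangle$. By (21) and the almost orthogonality proved above,

$$\partial_{\mathbf V}\mathcal C=-I+o(1)\quad\text{on }E.\tag{22}$$

So if $\mathcal J$ is critical among all configurations, then $\mathbf c=0$ and $J'(u)=0$.

It remains to see that our parameters give all directions. First drop the five linear conditions defining $\mathcal Z$. Then $\Theta$ ranges over an open set of conformal maps, which gives all variations of $V_\infty$. For fixed $\Theta$, the pairs $(q_j,x_j)$ give all variations of the standard bubbles. The variables $(x_0,q_0,\eta,\theta)$ are locally equivalent to $(z_0,\eta,\varrho)$. These are polar coordinates on the Möbius group, so they give all variations of $V_0$.

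Now rotate all the data on $S^3$, and compose $\Theta$ with the inverse rotation. This leaves the configuration unchanged. To leading order, rotations produce the constant mode of $\beta$ and the modes $\pm1$ of $\nu$. They are therefore transverse to the five conditions, and imposing those conditions loses no direction.

In case (H), $\mathcal J$ is invariant under hyperbolic isometries, by uniqueness. These move the center $x$ of $V_\infty$ in every direction. In the free case $\mathcal J$ is invariant under all Möbius maps. ∎

## 6. Expansion of the reduced energy

Define

$$W(\omega)=\frac1{|\omega|}+\sum_{j\in\mathbb Z\setminus0}\Big(\frac1{|\omega-je_1|}-\frac1{|j|}\Big),$$

$$P_1=\tfrac12\varphi(x)W(\omega)^2,\qquad P_2=\frac{3\mathsf d_1(\theta)^2-|\mathsf d(\theta)|^2}{4\pi}\sum_{n\ge1}n^{-3},\qquad P_3=\frac{a(x)\|b_\theta\|_2^2}{2|\omega|^4},$$

and

$$\mathcal E=P_1t_1+P_2t_2^3-P_3t_1^2t_2^2.$$

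In the free case put $\mathcal E=0$.

**Proposition 4.** *With $C_k=\frac13\sum_{j\in\mathbb Z_k}\int V_j^6$, which is independent of the parameters,*

$$\mathcal J=C_k+F(\zeta)+\delta^{12}\mathcal E+\tilde O(\delta^{13}).$$

**Proof.** In Steps 1 and 2 we work on $S^3$, and sums run over $\mathbb Z_k$. Put

$$\hat Z=w+\sum V_j,\qquad R_j=\hat Z-V_j.$$

**Step 1: the residual.** By (6) and (7),

$$w(x_j)+\sum_{i\ne j}q_iG(x_i,x_j)=-\partial_{q_j}F+(P^{-1}\ell)(x_j)+\tilde O(h^2).$$

Proposition 1(a), (13) and (14) therefore give

$$\sum R_j(x_j)^2\lesssim\delta^2,\qquad|\ell|\lesssim\delta^6.\tag{23}$$

On $\mathsf B_j$ we have $|R_j|+h|\nabla R_j|\lesssim1$. Thus for $j\ne0$,

$$\|U_j^4R_j\|_{L^{6/5}(\mathsf B_j)}\lesssim h|R_j(x_j)|+h^2,\qquad\int_{\mathsf B_j}U_j^4R_j^2\lesssim h^2R_j(x_j)^2+h^3.$$

For $j=0$ these quantities are $\tilde O(\eta^{1/2})$ and $\tilde O(\eta)$. Hence the first sequence has $\ell^{6/5}$ norm

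$$\lesssim h^{2/3}\delta+h^{7/6}+\eta^{1/2}\lesssim\delta^7,$$

and the second has sum $\tilde O(\delta^{14})$. Since $|R_j|\lesssim1+\sum_{i\ne j}U_i1_{\mathsf B_i}$, we also have

$$\sum_j\int_{S^3\setminus\mathsf B_j}U_j^5|R_j|\lesssim h^2+\eta^{5/2}h^{-2}\lesssim\delta^{15}.$$

Consider

$$P\hat Z-\hat Z^5-\ell=\sum V_j^5+(w+\Gamma)^5-\hat Z^5.$$

On $\mathsf B_j$ this is $\tilde O(U_j^4|R_j|+1)$. Outside the balls it is $\tilde O(\sum(h/r_j)^3)$, by (15). Consequently

$$\|P\hat Z-\hat Z^5-\ell\|_{6/5}+\|\mathcal C(\hat Z)\|\lesssim\delta^7.\tag{24}$$

For the constraint we used $\Pi_j\hat Z=\Pi_jR_j$ and $w\perp\mathcal H_1=E_\infty$.

**Step 2: the energy on the sphere.** The same estimates give

$$\int\hat Z^6=\sum\int(V_j^6+6V_j^5R_j)+\int(w+\Gamma)^6+\tilde O(\delta^{14}).$$

Expanding $\|\hat Z\|^2$, we obtain

$$J_0(\hat Z)=C_k+\mathcal N(\Gamma)-\tfrac12\sum_{i\ne j}\int V_i^5V_j+\tilde O(\delta^{14}).$$

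Each pair integral is symmetric in $i,j$, so we may assume $j\ne0$. By (13), splitting the integral at $r_j=|x_i-x_j|/2$,

$$\int V_i^5V_j=q_jV_i(x_j)+\tilde O(\mu_i^{1/2}h^2|i-j|^{-3}).$$

These errors sum to $\tilde O(h^2)$. So do the errors made by replacing $V_i(x_j)$ with $q_iG(x_i,x_j)$ for $i\ne0$.

For $i=0$, formulas (12) and (14) give the additional energy

$$\frac{q^2}2\sum_{j\in\mathbb Z\setminus0}\frac{3y_1^2-|y|^2}{4\pi|jh|^3}+\tilde O(\delta^{13})=\delta^{12}P_2t_2^3+\tilde O(\delta^{13}).$$

Therefore

$$J_0(\hat Z)=C_k+F(\zeta)+\delta^{12}P_2t_2^3+\tilde O(\delta^{13}).\tag{25}$$

In the free case the $P_2$ term is absent. There we put $\hat u=\hat Z$ and pass to Step 5.

**Step 3: the far field and the $L^2$ norm.** Subtract $R_0(x_0)=\tilde O(\delta)$ from the value of $\hat Z$ at $p\in S^3$. By (12)–(14),

$$\hat Z(p)=\frac q{4\pi h}W(\omega)+\tilde O(\delta).$$

Put $Q=4\pi\epsilon^{1/2}\hat Z(p)$. Then

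$$Q^2=\delta^{12}t_1W(\omega)^2+\tilde O(\delta^{13}).\tag{26}$$

In $\mathbb R^3$ write $\hat Z=Q\Phi(\cdot-x)+D$. On the sphere this means $D=\hat Z-2\hat Z(p)/|s+p|$. Near $p$ we have $|D|\lesssim|s-p|/h$ and $|\nabla D|\lesssim1/h$. The set $\{\chi\ne1\}$ lies in $\{|s-p|\le C\epsilon\}$. Hence

$$\|(1-\chi)D\|\lesssim\epsilon^{3/2}/h\lesssim\delta^8.$$

Split $D=D_0+D_1$ with $D_0=V_01_{\mathsf B_0}$. We use the identity

$$\|v\|_{L^2(\mathbb R^3)}^2=\epsilon^2\int_{S^3}v^2|s-p|^{-4}.$$

For $|s-p|\ge ch$ we have $|D_1|\lesssim|s+p|^{-1}+\sum_{j\ne0}U_j1_{\mathsf B_j}$. Together with the bound near $p$, this gives

$$\|D_1\|_{L^2(\mathbb R^3)}^2\lesssim\epsilon^2/h\lesssim\delta^{14}.$$

The ball $\mathsf B_0$ corresponds to a ball of radius comparable to $\delta^{-4}$ in the variable of $b_\varrho$. There $b_\varrho-b_\theta=O(\delta^3/(1+|z|))$, which has $L^2$ norm $O(\delta)$. Also $b_\theta=O((1+|z|)^{-2})$ and $|s-p|=h|\omega|(1+O(\delta+\delta^4|z|))$. Therefore

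$$\|D_0\|_{L^2(\mathbb R^3)}^2=\delta^{12}t_1^2t_2^2|\omega|^{-4}\|b_\theta\|_2^2+O(\delta^{13}).\tag{27}$$

The support of $D_0$ in $\mathbb R^3$ lies within $C\delta^2$ of $x$. Hölder's inequality now gives

$$\|D\|_{L^{6/5}(\Omega)}+\int\chi|D\mathsf G_x|\lesssim\delta^7.\tag{28}$$

**Step 4: the boundary correction.** Put

$$\hat u=\chi D+Q\mathsf G_x\in H_0^1(\Omega),\qquad v=\hat u-\hat Z=-(1-\chi)D-QH_x.$$

Then $\|v\|\lesssim\delta^6$, and $|v|\lesssim\delta^6$ where $\chi=1$. By (16) and (17),

$$\int\mathsf U^4v^2\lesssim\delta^{18}.$$

In particular $\|(\Pi_jv)_j\|+\|\hat u^5-\hat Z^5\|_{H^{-1}}\lesssim\delta^9$. Moreover,

$$(-\Delta-a)\hat u=-\chi\Delta\hat Z-a\chi D-2\nabla\chi\cdot\nabla D-D\Delta\chi.$$

The last three terms are $\tilde O(\delta^7)$ in $H^{-1}$, by Step 3. Also $\|(1-\chi)\Delta\hat Z\|_{6/5}\lesssim\epsilon^{5/2}$.

For the energy, (23) and (24) give $J_0'(\hat Z)v=\tilde O(\delta^{13})$. Hence

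$$J_0(\hat u)=J_0(\hat Z)+\tfrac12Q^2\|H_x\|^2+\tilde O(\delta^{13}).$$

By Step 3,

$$\int a\hat u^2=Q^2\int a\mathsf G_x^2+a(x)\|D_0\|_2^2+\tilde O(\delta^{13}).$$

Combining these with (3) and (25)–(27), we find that $J(\hat u)$ has the asserted expansion.

**Step 5: comparison with the critical value.** Let $\mathbf c^*\in E$ have the single nonzero component $c^*_\infty=P^{-1}\ell$. Steps 1 and 4 show that

$$\|\mathcal L'(\hat u,\mathbf c^*)\|\lesssim\delta^7,\qquad\|\mathbf c^*\|\lesssim\delta^6,\qquad\|\hat u-\chi Z\|\to0.$$

By Proposition 3,

$$\mathcal J=\mathcal L(\hat u,\mathbf c^*)+\tilde O(\delta^{14})=J(\hat u)+\tilde O(\delta^{13}).\qquad∎$$

## 7. Existence in dimension three

By Proposition 1(c), there are linear coordinates $(\zeta^+,\zeta^-)$ on $\mathcal Z$ such that

$$\tfrac12F''(0)(\zeta,\zeta)=\delta^{12}(|\zeta^+|^2-|\zeta^-|^2),\qquad\|\zeta\|\lesssim\delta(|\zeta^+|+|\zeta^-|).$$

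For $|\zeta^\pm|\le2$, Propositions 1(b) and 4 give

$$\delta^{-12}(\mathcal J-C_k-F(0))=|\zeta^+|^2-|\zeta^-|^2+\mathcal E+O(\delta^{1/2}).\tag{29}$$

Take a unit-speed line in these coordinates, using fixed charts for the other parameters. It is admissible. By Proposition 3(a), the $n$th derivative of the remainder along it is at most $C_nk^8$. Apply (4) with $\tau=\delta^{1/8}$ and $n$ large. We conclude that **the remainder in (29) tends to zero in $C^2$** on $|\zeta^\pm|\le1$.

Every solution obtained from Proposition 3 changes sign, by (21) with $j=1$ and $j=\infty$.

### 7.1. Proof of Proposition 2

In the free case, (29) gives a critical point of $\mathcal J$ with nondegenerate Hessian on $\mathcal Z$. It yields a sign-changing critical point $u$ of $J_0$, which is smooth on $S^3$ by elliptic regularity.

The directions in $\mathcal Z$ and the common Möbius motions span all configuration directions. So the kernel of the full Hessian $\mathcal J''$ consists exactly of the common Möbius motions.

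Let $J_0''(u)v=0$. By (22), there is $\dot{\mathbf V}$ such that $(\dot{\mathbf V},v)$ satisfies the linearized constraint. Uniqueness for the linearized reduction shows that $(v,0)$ is the derivative of $(u,\mathbf c)$ along $\dot{\mathbf V}$.

Since $\mathbf c=\dot{\mathbf c}=0$, we have $\dot{\mathbf V}\in\ker\mathcal J''$. Thus $\dot{\mathbf V}$ is a common Möbius motion. By equivariance, $v$ is tangent to the orbit of $u$. Fix one large $k$ and call this solution $B$. ∎

### 7.2. Cases (E) and (H)

Where $W>0$, all the $P_i$ are positive. Put

$$\Lambda=(P_1^6P_2^2P_3^{-3})^{1/5},\qquad t_1=\Lambda\tau_1/P_1,\qquad t_2=(\Lambda/P_2)^{1/3}\tau_2.$$

Then $\mathcal E$ is a positive constant times

$$(\tau_1+\tau_2^3-\tau_1^2\tau_2^2)\cdot(|\omega|W(\omega))^{12/5}\cdot\Xi(\theta)^{2/5}\cdot\Big(\frac{\varphi(x)^2}{a(x)}\Big)^{3/5},$$

where $\Xi=(3\mathsf d_1^2-|\mathsf d|^2)/\|b_\theta\|_2^3$. We choose a compact region for each factor.

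**The first factor** is critical at $\tau_1=(9/8)^{1/5}$, $\tau_2=2\tau_1^2/3$. Its value there is $5\tau_1/6>0$, and its Hessian has negative determinant.

**The second factor.** In the variable $\omega'=\omega/|\omega|^2$, the function $|\omega|W$ is harmonic and axially symmetric. At $\omega'=te_1$, with $\frac12<t<1$, it equals

$$1+\frac1{1-t}+\frac1{2t-1}-\frac3t+\frac1{1+t}+\frac1{2t+1}+\sum_{j\ge3}\frac2{jt(j^2t^2-1)}.$$

This is positive, because $\frac1{1-t}+\frac1{2t-1}\ge\frac4t$. It is strictly convex, because $\frac8{(2t-1)^3}>\frac6{t^3}$. It tends to infinity at both endpoints.

Its minimum on this interval is a critical point in $\mathbb R^3$. By harmonicity, the Hessian there is a positive multiple of $\operatorname{diag}(2,-1,-1)$.

For each of these two nondegenerate critical points, take a small product of two balls in Morse coordinates.

**The third factor.** The function $\Xi$ is continuous on the compact set $\{\mathsf q=0\}$, and smooth on $\mathcal S=\{\Xi>0\}$. Take the compact manifold $\{\Xi\ge c\}$, where $c$ is a small positive regular value.

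**The fourth factor.** In case (E), take $\{\varphi\le c'\}$, where $c'$ is a large regular value. In case (H), fix $x=0$.

Form the product of these regions with $SO(3)$ and the balls $|\zeta^\pm|\le1$. It is a product of compact manifolds. For large $k$, by (29), the outward derivative of $\mathcal J$ has a strict constant sign on the face belonging to each factor. Group the factors as $M^+\times M^-$ according to this sign, placing factors without boundary in $M^+$.

We finish with Ważewski's argument. Suppose $\mathcal J$ has no critical point in this product. Then every negative gradient trajectory, for a product metric, leaves through $M^+\times\partial M^-$. The exit time is continuous, because the crossings are transverse. This gives a retraction onto $M^+\times\partial M^-$, and hence a retraction of $M^-$ onto $\partial M^-$. A compact manifold admits no such retraction.

So $\mathcal J$ has an interior critical point. Proposition 3 gives a sign-changing solution $u_k$ for every large $k$, with

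$$J(u_k)=\frac k3\int U^6+O(1).$$

This proves Theorem B(a), and the existence part of Theorem A for $N=3$, $p=5$. ∎

### 7.3. Proof of Theorem B(b)

We have $\partial_\lambda\varphi_\lambda(x)=-\int\mathsf G_x^2<0$. So $\min\varphi_\lambda$ vanishes at most once in each interval free of eigenvalues. By part (a), it remains to treat the case where $\varphi_\lambda(x)<0$ for some $x$. This is the positive mass case of Cheikh Ali and Premoselli; here is a short argument.

Let $\mathcal G=(-\Delta-\lambda)^{-1}$, let $S$ be the Sobolev constant, and put

$$\mathsf m=\sup\Big\{\int f\,\mathcal Gf:\|f\|_{6/5}=1\Big\}.$$

Testing with a truncated $U^5$ concentrated at $x$ gives $\mathsf m>1/S$.

Ekeland's principle gives a maximizing sequence with $\mathcal Gf_n-\mathsf mf_n^{1/5}\to0$ in $L^6$. A subsequence therefore converges almost everywhere to some $f$. The operator $\mathcal G-(-\Delta)^{-1}$ is compact from $L^{6/5}$ to $L^6$. With $t=\int|f|^{6/5}$, the Brezis–Lieb lemma gives

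$$\mathsf m\le\mathsf m\,t^{5/3}+S^{-1}(1-t)^{5/3}.$$

Hence $t=1$ and the supremum is attained. A multiple of $f^{1/5}$ solves (2). ∎

## 8. Completion of Theorem A

By the results of [BS] and [GS] quoted in §1, two statements remain.

### 8.1. Infinite multiplicity for $N\ge4$ and $p=p_*$

We use the attainment theorem of [MM, §4]. Let $N(N-2)/4<\lambda<(N-1)^2/4$. Let $\mathcal K\subset O(N)$ be a closed group whose orbits are all infinite or single points. Let $\phi:\mathcal K\to\{\pm1\}$ be a continuous surjective homomorphism that is trivial on the stabilizer of some point. Then (1) has a nonzero solution with $u(gz)=\phi(g)u(z)$ for all $g\in\mathcal K$.

Apply this on $\mathbb C^2\times\mathbb R^{N-4}$ to the maps

$$(z_1,z_2,z')\mapsto(e^{it}z_1,e^{it+i\pi l/m}z_2,z'),\qquad\phi=(-1)^l.$$

Let $v_m$ be the resulting sign-changing solution, in its conformal form on the unit ball.

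Suppose a subsequence has bounded energy. The Poincaré–Sobolev inequality keeps $\|v_m\|_{2^*}$ away from zero. So, after rescaling about suitable centers $y_m$ at scales $s_m$, a subsequence has a nonzero weak limit.

Oddness under rotation by $\pi/m$ gives

$$m^2\int v_m^2|z_2|^{-2}\le\int|\nabla v_m|^2.$$

Hence $|(y_m)_2|/s_m\to\infty$. Rotations of the $z_2$-plane then produce arbitrarily many disjoint balls, each carrying a fixed amount of $\int|v_m|^{2^*}$. This is a contradiction, so the energies tend to infinity.

### 8.2. Nonexistence for $\lambda\ge(N-1)^2/4$

Put $n=(N-1)/2$ and $\kappa=\lambda-n^2\ge0$. Let $u$ solve (1). By the Brezis–Kato argument, $u$ is bounded and $C^2$ (see [MM, Lemma 5.1]). So $V=|u|^{p-1}$ lies in $L^q$ for some finite $q>N/2$.

**Step 1: $V$ decays exponentially.** For $0<\varepsilon<1$, the explicit kernel of $(-\Delta-\lambda-i\varepsilon)^{-1}$ is bounded by

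$$K(\rho)=C(1+\rho^{2-N})e^{-n\rho}.$$

Since $-\Delta$ has no eigenvalues, $\varepsilon(-\Delta-\lambda-i\varepsilon)^{-1}u\to0$ in $L^2$. Therefore $|u|\le K*|Vu|$.

Set $\frac1r=\frac12-\frac1{4q}$ and $\frac1s=\frac1r+\frac1q$, so that $2<r<s'$. The Kunze–Stein inequality $L^t*L^2\subset L^2$ holds for $1\le t<2$ on the isometry group [C]. Interpolating with $L^1*L^\infty\subset L^\infty$ gives $L^s*L^r\subset L^r$.

For small $\tau>0$, the function $e^{\tau\rho}K$ lies in $L^r$ on $\{\rho>1\}$ and in $L^{q'}$ on $\{\rho<1\}$. Convolution with it therefore maps $L^s$ to $L^r$. With the weight $e_M=\min(e^{\tau\rho},M)$ we obtain

$$\|e_Mu\|_r\le C\|V\|_{L^q(\rho>R)}\|e_Mu\|_r+C_R.$$

Take $R$ large and let $M\to\infty$. Local elliptic estimates then give $|u|\le Ce^{-\tau\rho}$.

**Step 2: $u$ vanishes.** We use a monotonicity argument of Kato–Agmon–Simon type; compare [Bo] for the threshold $\kappa=0$. Regard $v=(\sinh\rho)^nu$ as a function of $\rho$ with values in $L^2(S^{N-1})$. For $\rho\geq1$ and some $0<\gamma\le1$,

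$$v''=-\frac{\Delta_Sv}{\sinh^2\rho}-\kappa v+\mathcal Vv,\qquad\mathcal V=\frac{n(n-1)}{\sinh^2\rho}-V=O(e^{-2\gamma\rho}).$$

Put $A(v)=\|\nabla_Sv\|^2/\sinh^2\rho$ and $E=\|v'\|^2+\kappa\|v\|^2-A(v)$. Since $u\in H^1$, the functions $\|v\|^2$, $\|v'\|^2$ and $A(v)$ are integrable. We have

$$E'=2\coth\rho\,A(v)+2\langle\mathcal Vv,v'\rangle.$$

Integrating from infinity gives $E\le Ce^{-2\gamma\rho}$. Also

$$(e^{\gamma\rho}E)'\ge e^{\gamma\rho}\big(\gamma\|v'\|^2+2\langle\mathcal Vv,v'\rangle\big).$$

Hence $\int_1^\infty e^{\gamma\rho}\|v'\|^2<\infty$, and so $\|v\|\le Ce^{-\gamma\rho/2}$.

For $m\ge1$ put $f=\rho^mv$ and

$$E_m=\|f'\|^2+\Big(\kappa+\frac{m(m+1)}{\rho^2}\Big)\|f\|^2-A(f).$$

Direct differentiation gives

$$\frac{(\rho^3E_m)'}{\rho^2}=(4m+3)\|f'\|^2+\Big(3\kappa+\frac{m(m+1)}{\rho^2}\Big)\|f\|^2+(2\rho\coth\rho-3)A(f)+2\rho\langle\mathcal Vf,f'\rangle.$$

This is nonnegative for $\rho\ge\rho_0$, with $\rho_0$ independent of $m$. Exponential decay gives $\liminf_{\rho\to\infty}\rho^3E_m\le0$. So $E_m\le0$ on $[\rho_0,\infty)$.

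Divide by $m^2\rho^{2m}$ and let $m\to\infty$. This gives $v=0$ for $\rho\ge\rho_0$. Unique continuation gives $u\equiv0$, which completes the proof of Theorem A. ∎
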